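# The range of the planar inverse conductivity problem and reconstruction with an unknown boundary

Claude

*Autonomous unpublished manuscript*

**Abstract.** We characterize the boundary data of two-dimensional electrical impedance tomography. The determinant inequalities that Ingerman and Morrow found to be necessary are also sufficient, provided that conductivities are allowed to be matrix-valued measures. They describe exactly the closure of the set of Dirichlet-to-Neumann maps. Two further conditions single out the data of bounded, uniformly positive conductivities. We also prove that resistor networks fitted to electrode measurements converge to a deformed image of the conductivity. This requires no smoothness, no regularization and no knowledge of the shape of the boundary.

## 1. Introduction.

Electrical impedance tomography (EIT) seeks the conductivity of a body from voltages and currents on its surface. Let $D\subset\mathbb R^2=\mathbb C$ be the unit disc and $T=\partial D$. A *conductivity* is a bounded, measurable, uniformly positive definite, real symmetric matrix function $A$ in $D$. For a real voltage $h\in H^{1/2}(T)$, let $u^h\in H^1(D)$ solve
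$$\nabla\cdot A\nabla u^h=0,\qquad u^h|_T=h .$$
The measurements are the Dirichlet-to-Neumann form
$$\Lambda_A[h,g]=\int_D A\nabla u^h\cdot\nabla u^g\,dx,\qquad \Lambda_A[h]=\Lambda_A[h,h].$$
We regard such forms as defined on real $C^\infty(T)$, and $\Lambda_n\to\Lambda$ means that $\Lambda_n[h]\to\Lambda[h]$ for every smooth $h$.

The inverse problem goes back to Calderón [Ca]. In the plane, uniqueness for scalar conductivities is due to Nachman [Na] and, without smoothness, to Astala and Päivärinta [AP]. Matrix conductivities are determined up to a change of variables [Sy, ALP]. For higher dimensions see [SU] and the recent preprints [O1, O2].

In practice the shape of the body is uncertain. Kolehmainen, Lassas and Ola [KLO] model this by an unknown domain $\Omega$ with a scalar conductivity $\gamma$ and an unknown map $f_m:\partial\Omega\to T$. The available data are
$$\Lambda_m[h]=\Lambda_\gamma[h\circ f_m].$$
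If $f_m$ has a quasiconformal extension $F_m:\Omega\to D$, then $\Lambda_m=\Lambda_A$ for the push-forward $A=(F_m)_*\gamma$, and $\det A=\gamma^2\circ F_m^{-1}$. By isothermal coordinates every $\Lambda_A$ arises in this way. Under Hölder assumptions, [KLO] shows that a unique least anisotropic conductivity fits $\Lambda_m$, and that its determinant gives a deformed image of $\gamma$. It is computed there by non-convex minimization.

Two questions lie behind this work. Which forms $\Lambda$ can occur as data? And can the image be computed from electrode readings alone, with guaranteed convergence?

The first is the characterization problem of EIT. For planar resistor networks it was solved by Curtis, Ingerman and Morrow [CIM] and by Colin de Verdière, Gitler and Vertigan [CGV]: certain minors of the response matrix must have prescribed signs. Ingerman and Morrow [IM] proved that the same inequalities are necessary in the continuum. Sufficient conditions are known for layered media [In], and for Riemannian surfaces, which correspond to $\det A=1$ [Sh, BK]. We know of no characterization for general conductivities.

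For the second question, Borcea, Druskin and Guevara Vasquez [BDG] proposed fitting a network to the data. The convergence proofs for network inversion that we know of concern one-dimensional problems [BDK].

We answer both questions. The statements need two definitions. For $h\in C^\infty(T)$ let
$$S_h(p,q)=\frac{(h(p)-h(q))^2}{|p-q|^2},\qquad S_h(p,p)=h'(p)^2 .$$
This function is continuous on $T\times T$.

**Definition 1.1.** *A symmetric bilinear form $\Lambda$ is* totally positive *if*
$$\Lambda[h]=\int_{T\times T}S_h\,dM\tag{1}$$
*for a finite symmetric measure $M\ge0$, and*
$$\det\big(-\Lambda[h_i,g_j]\big)_{i,j=1}^k\ge0\tag{2}$$
*whenever $k\geq 1$ and $h_1,\dots,h_k,g_k,\dots,g_1$ are smooth nonnegative functions supported in disjoint closed arcs lying in this cyclic order.*

Formula (1) is the Beurling–Deny representation, which expresses the maximum principle. Condition (2) is that of Ingerman and Morrow.

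Write $\xi^\perp=(-\xi_2,\xi_1)$, and let $\operatorname{cof}$ denote the cofactor matrix.

**Definition 1.2.** *A* generalized conductivity *is a matrix-valued measure on $\overline D$ of the form*
$$\sigma=\operatorname{cof}\nabla^2\varphi+(x^\perp\otimes x^\perp)\,\nu ,$$
*where the* potential *$\varphi$ is convex in $D$, $\Delta\varphi$ has finite mass, and $\nu\ge0$ is a finite measure on $T$. Its Dirichlet-to-Neumann form is*
$$\Lambda_\sigma[h]=\inf\Big\{\int_{\overline D}\nabla\psi\cdot\sigma\nabla\psi:\ \psi\in C^\infty(\overline D),\ \psi|_T=h\Big\}.$$

A smooth conductivity takes this form when two solutions are used as coordinates. This parametrization by convex functions was introduced into EIT by Desbrun, Donaldson and Owhadi [DDO].

A *network* $\Gamma$ is a finite graph embedded in $\overline D$, with conductances $c_{ab}>0$ on its edges. It meets $T$ only at vertices, called boundary nodes, and every vertex is connected to a boundary node. Its response $\Lambda_\Gamma[h]$ is the minimum of $\sum c_{ab}(u(a)-u(b))^2$ over all $u$ equal to $h$ at the boundary nodes.

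**Theorem 1.3.** *For a symmetric bilinear form $\Lambda$ on $C^\infty(T)$ the following are equivalent.*

1. *$\Lambda$ is totally positive.*
2. *$\Lambda$ is a limit of responses of networks.*
3. *$\Lambda=\Lambda_\sigma$ for a generalized conductivity $\sigma$.*
4. *$\Lambda$ is a limit of forms $\Lambda_{\gamma_n}$ with positive scalar $\gamma_n\in C^\infty(\overline D)$.*

Thus convex functions play the part in planar EIT that Krein's strings play in one-dimensional inverse spectral theory.

Each network produces an image, as follows. Let $U$ be the $\mathbb R^2$-valued discrete harmonic function with $U(p)=p$ at the boundary nodes. Draw each edge $ab$ as the segment from $U(a)$ to $U(b)$, as in Tutte [Tu]. With $e=U(b)-U(a)$, define a measure $\sigma_\Gamma$ by
$$\int X:\sigma_\Gamma=\sum_{ab}c_{ab}\int_0^1e\cdot X(U(a)+te)\,e\,dt\tag{3}$$
for continuous matrix functions $X$. We shall see that $\sigma_\Gamma$ is a generalized conductivity. Its potential $\varphi_\Gamma$ is the piecewise affine Maxwell–Cremona lift of the drawing.

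Let $\mu_\Gamma$ be the Monge–Ampère measure of $\varphi_\Gamma$, that is, $\mu_\Gamma(E)=|\partial\varphi_\Gamma(E)|$ for $E\subset D$. If the drawing is an embedding, $\mu_\Gamma$ has one atom at each interior vertex $U(a)$. Its mass is the area of the convex polygon with sides $c_{ab}(U(b)-U(a))$.

For a conductivity $A$, let $v^h$ be the conjugate of $u^h$, defined by
$$\nabla v=(A\nabla u)^\perp\tag{4}$$
and $\int_Tv^h=0$. Put $U_A=(u^{x_1},u^{x_2})$ and $W_A=(-v^{x_2},v^{x_1})$. The map $U_A$ is a homeomorphism of $\overline D$ by [AN].

**Theorem 1.4.** *For every conductivity $A$ there is exactly one generalized conductivity $\sigma$ with $\Lambda_\sigma=\Lambda_A$. It has $\nu=0$, and it has a potential $\varphi\in C^1(D)$ with $\nabla\varphi=W_A\circ U_A^{-1}$.*

*If $\Gamma_n$ are any networks with $\Lambda_{\Gamma_n}\to\Lambda_A$, then $\varphi_{\Gamma_n}\to\varphi$ locally uniformly after the addition of affine functions, and*
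$$\int\chi\,d\mu_{\Gamma_n}\to\int_D\chi\,\big(\det A\circ U_A^{-1}\big)\,dx,\qquad\chi\in C_c(D).\tag{5}$$

Nothing is assumed about the graphs or the sizes of the conductances. In contrast, the stability result for G-convergence in [AC] assumes common ellipticity bounds.

We can now describe the data of ordinary conductivities. Here $\Lambda_1$ is the form of the conductivity $1$.

**Theorem 1.5.** *Let $0<\gamma_-\le\gamma_+<\infty$. A symmetric bilinear form $\Lambda$ equals $\Lambda_A$ for a conductivity with $\gamma_-\le\sqrt{\det A}\le\gamma_+$ if and only if the following hold.*

1. *$\Lambda$ is totally positive.*
2. *$\Lambda[h]\le C\Lambda_1[h]$ for some $C$ and all $h$.*
3. *For some sequence of networks with $\Lambda_{\Gamma_n}\to\Lambda$, and all $0\le\chi\in C_c(D)$,*
$$\gamma_-^2\int\chi\,dx\le\liminf\int\chi\,d\mu_{\Gamma_n}\le\limsup\int\chi\,d\mu_{\Gamma_n}\le\gamma_+^2\int\chi\,dx .$$

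*In that case condition 3 holds for every such sequence.*

Equivalently, these conditions describe the data $\Lambda_m$ of all scalar conductivities $\gamma_-\le\gamma\le\gamma_+$ with an unknown boundary. Condition 3 involves no search. It can be tested on the networks that Section 4 constructs from $\Lambda$.

**Remark 1.** The deformation in (5) can be undone up to a conformal map. The map $F=u^{x_1}+iv^{x_1}=(x_1+i\partial_2\varphi)\circ U_A$ is quasiregular, so its fibres are discrete. They are also connected, by convexity of $\varphi$. Hence $F$ is quasiconformal, and (4) gives $F_*A=\operatorname{diag}(1,\det A\circ F^{-1})$. This matrix is known from $\varphi$, and its isothermal coordinates give a conformal copy of $(\Omega,\gamma)$.

Section 2 proves that $\Lambda_\sigma$ behaves continuously under weak limits, with no ellipticity bounds. Section 3 identifies the points of a body by the values that solutions omit. The theorems are proved in Section 4. Section 5 treats electrode data, and Section 6 gives two examples.

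## 2. Networks and generalized conductivities.

We use the following known results.

**(A)** [IM] Let $\gamma\in C^\infty(\overline D)$ be a positive scalar, and let $K(p,q)$, $p\ne q$, be the kernel of its Dirichlet-to-Neumann map. Then $\det(-K(p_i,q_j))>0$ for distinct points $p_1,\dots,p_k,q_k,\dots,q_1$ in cyclic order.

**(B)** [CIM, CGV] Let $p_1,\dots,p_n\in T$ be distinct and $r_{ij}=r_{ji}$. The form $\sum_{i<j}r_{ij}(h(p_i)-h(p_j))^2$ is the response of a network with these boundary nodes if and only if $\det(r_{i_aj_b})\ge0$ whenever $p_{i_1},\dots,p_{i_k},p_{j_k},\dots,p_{j_1}$ are distinct and in cyclic order. Such a network can be found by a finite algorithm.

**(C)** [AN] Suppose that two solutions of $\nabla\cdot A\nabla u=0$ map $T$ homeomorphically onto a convex curve, preserving orientation. Then they map $\overline D$ homeomorphically onto the enclosed region, with Jacobian positive almost everywhere.

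The discrete version is in [Tu, Fl]. Give the edges of a simplicial triangulation of the disc positive conductances. If a harmonic map sends the boundary vertices in order to the corners of a strictly convex polygon, its piecewise affine extension is injective.

**(D)** [JKO] A sequence $A_n$ with common ellipticity bounds has a subsequence that G-converges to a conductivity $B$. Then $\Lambda_{A_n}\to\Lambda_B$. Weak $H^1$ limits of $A_n$-solutions are $B$-solutions, and their energy densities converge as distributions in $D$. Every conductivity is a G-limit of scalar ones [MS].

In this section, weak convergence of measures is tested against $C(\overline D)$. We call $\sigma$ *regular* if $\nu=0$, $\varphi\in C^\infty(\overline D)$ and $\nabla^2\varphi>0$ on $\overline D$. A regular $\sigma$ is an ordinary conductivity, and the two definitions of $\Lambda_\sigma$ agree. The functions $x_1,x_2$ are solutions for it, with conjugates $\partial_2\varphi,-\partial_1\varphi$ up to constants.

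**Lemma 2.1.** *A finite measure $\sigma$ on $\overline D$ with values in the positive semidefinite symmetric matrices is a generalized conductivity if and only if*
$$\int_{\overline D}\sigma\nabla\psi=0\quad\text{for all }\psi\in C^1(\overline D)\text{ with }\psi|_T=0.\tag{6}$$
*Generalized conductivities form a weakly closed set, and each is a weak limit of regular ones.*

**Proof.** A symmetric divergence-free distribution in $D$ has the form $\operatorname{cof}\nabla^2\varphi$, and it is positive semidefinite exactly when $\varphi$ is convex. If it has finite mass, it satisfies (6). Indeed, cutting $\psi$ off near $T$ keeps $\nabla\psi$ bounded, so dominated convergence applies. For a measure carried by $T$, (6) says that $\sigma x=0$. This proves the equivalence, and closedness follows.

To approximate $\operatorname{cof}\nabla^2\varphi$, replace $\varphi$ by $\varphi(r\,\cdot)$, where $r\uparrow1$ through radii of circles that carry no mass. Then mollify and add a small multiple of $|x|^2$. A boundary atom $(p^\perp\otimes p^\perp)\delta_p$ is a limit of measures carried by short chords. These have potentials $|l|$ with $l$ affine, so they are covered by the first case. Finally, every $\nu$ is a limit of finite sums of atoms. $\Box$

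For a network, (3) gives
$$\int\sigma_\Gamma\nabla\psi=\sum_a\psi(U(a))\sum_bc_{ab}\big(U(a)-U(b)\big).$$
The inner sum vanishes at interior vertices, so $\sigma_\Gamma$ satisfies (6). Also
$$\operatorname{tr}\sigma_\Gamma(\overline D)=\Lambda_\Gamma[x_1]+\Lambda_\Gamma[x_2].\tag{7}$$

The next estimate is a form of Radó's gradient bound for saddle surfaces. Its constant does not depend on the medium.

**Lemma 2.2.** *Let $h\in C^\infty(T)$ and $L=C_0\|h\|_{C^2}$, where $C_0$ is a suitable absolute constant.*

1. *For regular $\sigma$, the solution $u=u^h$ is $L$-Lipschitz.*
2. *For a network, there is an $L$-Lipschitz function $u$ on $\overline D$ with $u|_T=h$, affine on each segment of the drawing, such that $u\circ U$ is discrete harmonic.*

**Proof.** Assume $h\neq0$. If $C_0$ is large and $|\xi|\le1/L$, then $p\mapsto p+h(p)\xi$ parametrizes a strictly convex Jordan curve. In the regular case $x\mapsto x+u(x)\xi$ is therefore injective, by (C). If $|u(x)-u(x')|>L|x-x'|$, the choice $\xi=-(x-x')/(u(x)-u(x'))$ contradicts this.

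For a network, let $\tilde u$ be the discrete harmonic extension of $h$. Extend $\tilde u$ and $U$ affinely along the edges, and put $\tilde u=h$ and $U=\mathrm{id}$ on $T$. We claim that
$$|\tilde u(y)-\tilde u(y')|\le L|U(y)-U(y')|,\qquad y,y'\in\Gamma\cup T.$$
Subdivide the edges into resistors in series, so that $\Gamma$ is a subcomplex of a simplicial triangulation of $\overline D$ with $y,y'$ among its vertices. Declare all vertices on $T$ to be boundary nodes, and give the new edges conductance $\varepsilon$. The discrete part of (C) and the argument above give the inequality for this network. As $\varepsilon\to0$, its harmonic functions stay bounded and converge on $\Gamma$ to those of $\Gamma$. This proves the claim.

Thus $u(U(y))=\tilde u(y)$ defines an $L$-Lipschitz function on $U(\Gamma)\cup T$. Extend it to $\overline D$ with the same constant. $\Box$

**Lemma 2.3.** *Let each $\sigma_n$ be either regular or the measure of a network, and let $\Lambda_n$ be the corresponding Dirichlet-to-Neumann form or response. If $\sigma_n\to\sigma$ weakly, then $\Lambda_n\to\Lambda_\sigma$.*

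**Proof.** Fix $h$, and call $\psi\in C^\infty(\overline D)$ admissible if $\psi|_T=h$. With $u_n$ from Lemma 2.2, every admissible $\psi$ satisfies
$$\Lambda_n[h]=\int\nabla\psi\cdot\sigma_n\nabla\psi-\int(u_n-\psi)\,\nabla^2\psi:\sigma_n .\tag{8}$$
In the regular case this follows from $\Lambda_n[h]=\int\sigma_n\nabla u_n\cdot\nabla\psi$ by integrating the term with $u_n-\psi$ by parts. For a network, start from $\Lambda_n[h]=\sum c_{ab}\int_0^1u_n'\psi'\,dt$, with derivatives along the segments, and do the same on each segment. The endpoint terms at a vertex $a$ add up to
$$(u_n-\psi)(U(a))\ \nabla\psi(U(a))\cdot\sum_bc_{ab}\big(U(a)-U(b)\big),$$
which is zero at both interior vertices and boundary nodes.

Every subsequence has a further subsequence along which $u_n\to u$ uniformly. By (8), $\Lambda_n[h]$ then tends to a number $\lambda$, and
$$\lambda=\int\nabla\psi\cdot\sigma\nabla\psi-\int(u-\psi)\,\nabla^2\psi:\sigma$$
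for all admissible $\psi$.

Since $u$ is Lipschitz and $u|_T=h$, there are admissible $\psi_j$ that tend uniformly to $u$ and have bounded gradients. Apply the $i$th component of (6) to $(\psi_j-\psi)\partial_i\psi$ and sum over $i$. This gives
$$\lambda=\lim_j\langle\nabla\psi_j,\nabla\psi\rangle,\qquad\text{where }\langle X,Y\rangle=\int X\cdot\sigma Y .$$
Let $G$ be a weak limit point of $\nabla\psi_j$ in the Hilbert space with this inner product. Then $\lambda=\langle G,\nabla\psi\rangle$ for every admissible $\psi$. Taking $\psi=\psi_j$ gives $\lambda=\|G\|^2$, and so
$$\|\nabla\psi\|^2=\lambda+\|\nabla\psi-G\|^2 .$$
The admissible gradients form a convex set, so $G$ lies in their norm closure. Hence $\lambda=\Lambda_\sigma[h]$. $\Box$

Basok, Chelkak, Laslier and Russkikh [BCLR] proved convergence of harmonic functions on Tutte drawings when the limiting potential is uniformly convex. Lemma 2.3 allows any limit, which we need because nothing is known in advance about the medium behind the data.

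## 3. Exponentially growing solutions and interior points.

Fix a conductivity $A$ and extend it by the identity outside $D$. By Meyers' theorem [Me] we can fix $p>2$ such that, for $q=p$ and for the conjugate exponent $q=p'$, the operator $\nabla\cdot A\nabla$ is an isomorphism $W_0^{1,q}(D)\to W^{-1,q}(D)$. We can also require the same for the homogeneous spaces on $\mathbb R^2$, and that solutions belong to $W^{1,p}_{loc}$.

Let $\mathcal X$ be the real vector space of all $F=u+iv\in W^{1,p}(D)$ that satisfy (4). Its elements are continuous on $\overline D$. Those with $u|_T$ smooth form a dense subspace.

The following is an analogue of the Gleason–Kahane–Żelazko theorem [Gl, KZ]. When $\det A=1$, the space $\mathcal X$ is an algebra, and Belishev [Be] used the characters of such algebras to recover surfaces. In general there is no multiplication in $\mathcal X$.

**Proposition 3.1.** *Let $\ell:\mathcal X\to\mathbb C$ be real-linear, and suppose that $\ell(F)\in F(\overline D)$ for all $F$. Then there is $y\in\overline D$ with $\ell(F)=F(y)$ for all $F$.*

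We first recall the solutions of Astala and Päivärinta. Let $\Psi=z+O(1/z)$ be the quasiconformal map of the plane, conformal outside $\overline D$, for which $\Psi_*A$ is a scalar $\gamma$ (see [ALP]). In the coordinate $\Psi$, equation (4) becomes $\bar\partial f=\kappa\overline{\partial f}$ with $\kappa=(1-\gamma)/(1+\gamma)$. The following facts are from [AP, Sections 4–8]. In the notation used there, $F_c=c\,f_{\lambda\kappa}\circ\Psi$ with $\lambda=\bar c/c$.

**(E1)** For $c,k\in\mathbb C$ there is a unique solution $F_c(\cdot,k)$ of (4) in the plane with $F_c=e^{ikz}(c+O(1/z))$. It is real-linear in $c$ and smooth in $k$, and $F_c(\cdot,0)=c$.

**(E2)** For $c,k\ne0$ we have $F_c=c\,e^{ik\Phi_c}$. Here $\Phi_c(\cdot,k)=z+O(1/z)$ is a homeomorphism of the plane, holomorphic outside $\overline D$ and continuous in $k$. The quantity $\epsilon(k)=\sup_{z,c}|\Phi_c(z,k)-\Psi(z)|$ is bounded and tends to $0$ as $k\to\infty$.

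**(E3)** There is a bounded function $\tau(k)$ such that, for each $z$, both $\operatorname{Re}F_1-i\operatorname{Re}F_i$ and $\operatorname{Im}F_1-i\operatorname{Im}F_i$ solve
$$\partial_{\bar k}w=-i\tau\overline w .\tag{9}$$

**Proof of Proposition 3.1.** *Step 1: logarithms.* Since $|\ell(F)|\le\max_{\overline D}|F|$, the real and imaginary parts of $\ell$ are given by integrating $u$ and $v$ against real measures on $\overline D$.

Let $m$ denote either $\ell$ or evaluation at a point $z\in\mathbb C$, and write
$$m(F_c(\cdot,k))=P(k)c+Q(k)\bar c .$$
This is nonzero for $c\ne0$, because $F_c$ has no zeros. The functions $P,Q$ are continuous, with $P(0)=1$ and $Q(0)=0$. Hence $|P|>|Q|$ everywhere. For $s\in\mathbb C$, the function
$$w=e^sP+\overline{e^sQ}=\operatorname{Re}\big(e^sm(F_1)\big)-i\operatorname{Re}\big(e^sm(F_i)\big)$$
therefore has no zeros. It solves (9) in distributions, being a real superposition of the solutions in (E3). Its continuous logarithm with value $s$ at $k=0$ is
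$$s+\log P+\operatorname{Log}\Big(1+\frac{\overline{e^sQ}}{e^sP}\Big),\tag{10}$$
where $\log P(0)=0$ and $\operatorname{Log}$ is the principal branch. Call this logarithm $\delta_s$ when $m=\ell$, and $\delta_{z,s}$ when $m$ is evaluation at $z$.

Each such logarithm $\delta$ satisfies $\bar\partial\delta=-i\tau e^{-2i\operatorname{Im}\delta}$. So the difference $d$ of any two of them satisfies $|\bar\partial d|\le C|d|$. By the similarity principle, on every disc $d$ is a holomorphic function times the exponential of a continuous function. Thus the winding number of $d$ along a circle counts its zeros inside, with positive multiplicities.

For evaluation at $z$ we have $ik\Phi_1=\log P+\operatorname{Log}(1+Q/P)$. Moreover, $|e^{-s}w|$ lies between the least and the greatest value of $|F_c(z,k)|$ over $|c|=1$. By (10) and (E2), $\delta_{z,s}(k)$ is continuous in $z$ and
$$|\delta_{z,s}(k)-s-ik\Psi(z)|\le\pi+2|k|\epsilon(k).\tag{11}$$

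*Step 2: behaviour for large $k$.* Fix $s$ and consider the functions $\delta_s(Rk)/R$ as $R\to\infty$. Their $\bar\partial$-derivatives are bounded, their real parts are at most $C|k|+o(1)$, and their values at $0$ tend to $0$. On any disc, subtracting the Cauchy transform of the $\bar\partial$-derivative leaves a normal family of holomorphic functions. So along a sequence $R_j\to\infty$ they converge locally uniformly to a function $\delta_\infty$. Since $\bar\partial\delta_\infty$ is bounded, $\delta_\infty$ lies in $W^{1,q}_{loc}$ for all $q<\infty$ and is differentiable almost everywhere.

Suppose that $\bar\partial\delta_\infty(k_0)\ne0$ at a point of differentiability. Choose $z$ with $i\Psi(z)=\partial\delta_\infty(k_0)$, and put $s'=\delta_\infty(k_0)-ik_0\Psi(z)$. Then $\delta_\infty(k)-s'-ik\Psi(z)$ has winding number $-1$ on a small circle about $k_0$. By (11), for large $j$ the difference $\delta_s-\delta_{z,R_js'}$ has winding number $-1$ on that circle dilated by $R_j$. This contradicts Step 1.

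Hence $\delta_\infty$ is entire. It vanishes at $0$ and its real part is at most $C|k|$. Therefore $\delta_\infty(k)=ik\Psi(y)$ for some $y\in\mathbb C$.

*Step 3: identification of the point.* This step follows the final degree argument of [AP]. If $z\ne y$, then $\delta_s-\delta_{z,s}$ has winding number one on $|k|=R_j$ for large $j$. It vanishes at $k=0$, so it has no other zero. On the other hand, for fixed $k\ne0$ the map $z\mapsto\delta_{z,s}(k)$ is onto $\mathbb C$, by (11) and Brouwer's theorem. It must therefore take the value $\delta_s(k)$ at $z=y$. Thus $\delta_s=\delta_{y,s}$.

By (10), $\operatorname{Im}(\delta_s-\delta_0)$ is bounded, so (11) shows that $y$ does not depend on $s$. Consequently
$$\ell(F_c(\cdot,k))=F_c(y,k)\quad\text{for all }c,k .$$
For small $k\ne0$ the function $F_1(\cdot,k)$ is injective on $\overline D\cup\{y\}$, by (E2). The hypothesis on $\ell$ then gives $y\in\overline D$.

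*Step 4: density.* It remains to show that the real span of the functions $F_c(\cdot,k)$ is dense in $\mathcal X$. This span contains the constants. By Meyers' theorem it suffices to show that the traces of the real parts are dense in the trace space of $W^{1,p}(D)$.

Let $\eta\in W^{1,p}(D)^*$ annihilate $W_0^{1,p}(D)$ and all $\operatorname{Re}F_c(\cdot,k)$. Since $\eta(1)=0$, we can write $\eta(\psi)=\int_DY\cdot\nabla\psi$ with $Y\in L^{p'}(D)$. Hence there is a function $\omega$ with $\nabla\omega\in L^{p'}(\mathbb R^2)$ and
$$\int_{\mathbb R^2}A\nabla\omega\cdot\nabla\psi=\eta(\psi)$$
for all compactly supported $\psi\in W^{1,p}$. Outside $\overline D$ the function $\partial\omega$ is holomorphic, and it is $O(z^{-2})$ because $p'<2$. After subtracting a constant we have $\omega=\operatorname{Re}H$ there, with $H$ holomorphic and $H(\infty)=0$.

Green's formula turns $\eta(\operatorname{Re}F_c)=0$ into $\operatorname{Im}\oint_{|z|=2}H\,dF_c=0$. Suppose that $H=bz^{-n}+O(z^{-n-1})$ with $b\ne0$. Expanding $F_c=ce^{ik\Phi_c}$ in powers of $k\Phi_c$ gives, uniformly for $|c|=1$ as $k\to0$,
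$$\oint H\,dF_c=\frac{2\pi i\,b\,c\,(ik)^n}{(n-1)!}+O(|k|^{n+1}).$$
This cannot be real for all $c$, so $H=0$. Then $\omega\in W_0^{1,p'}(D)$, and it solves the homogeneous equation in $D$. Hence $\omega=0$ and $\eta=0$. $\Box$

## 4. Proof of main results.

**Proof of Theorem 1.3.** *1 implies 2.* Let $J=|p-q|^{-2}M$ off the diagonal, and let $\nu$ be the diagonal part of $M$, viewed as a measure on $T$. Given $n$, $\varepsilon\in(0,1)$ and an angle $\theta$, put $p_j=e^{i(\theta+2\pi j/n)}$. Let $I_j$ be the closed arc with centre $p_j$ and length $2\pi(1-\varepsilon)/n$, and set
$$r_{ij}=2J(I_i\times I_j),\qquad i\ne j.$$
If $h$ and $g$ have disjoint supports, then $-\Lambda[h,g]=2\int h(p)g(q)\,dJ$. Approximating the indicator functions of the arcs in (2), we see that the $r_{ij}$ satisfy the hypothesis of (B).

Take a network given by (B). Add edges $p_jp_{j+1}$ of conductance $\nu([p_j,p_{j+1}))/|p_{j+1}-p_j|^2$ wherever this number is positive. The response of the resulting network is
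$$\int_{p\ne q}\rho(p,q)\,S_h(\hat p,\hat q)\,dM+\sum_j\nu([p_j,p_{j+1}))\,S_h(p_j,p_{j+1}).\tag{12}$$
Here $\hat p$ is the centre of the arc containing $p$. The weight is $\rho=|\hat p-\hat q|^2/|p-q|^2$ if $p$ and $q$ lie in different arcs, and $\rho=0$ otherwise.

We have $\rho\le C\varepsilon^{-2}$ for all $n$ and $\theta$. Fix $p\ne q$. The proportion of angles $\theta$ for which $p$ or $q$ misses all the arcs is at most $2\varepsilon$. For the other angles, $\rho(p,q)\to1$ uniformly as $n\to\infty$. By Fatou's lemma,
$$\limsup_{n\to\infty}\frac1{2\pi}\int_0^{2\pi}\int_{p\ne q}|\rho-1|\,dM\,d\theta\le2\varepsilon .$$
We can thus choose $\varepsilon_n\to0$ and $\theta_n$ so that $\int_{p\neq q}|\rho-1|\,dM\to0$. Since $S_h$ is uniformly continuous, (12) then tends to $\Lambda[h]$ for every $h$.

*2 implies 3.* By (7) the measures $\sigma_{\Gamma_n}$ have bounded mass. A weak limit point $\sigma$ is a generalized conductivity by Lemma 2.1, and $\Lambda=\Lambda_\sigma$ by Lemma 2.3.

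*4 implies 1.* Let $\gamma$ be a smooth scalar conductivity. Applying its Dirichlet-to-Neumann map to $(h-h(p))^2$ at the point $p$ gives
$$\big(\Lambda_\gamma(h^2)-2h\Lambda_\gamma h\big)(p)=\int_TK(p,q)(h(q)-h(p))^2\,dq .$$
Integration in $p$ yields (1), with $dM=-\frac12|p-q|^2K\,dp\,dq$. This measure is nonnegative by (A). Inequality (2) follows from (A) and the multilinearity of the determinant.

Both properties pass to limits. This is clear for (2). For (1), note that $S_{x_1}+S_{x_2}=1$. So the masses $\Lambda_{\gamma_n}[x_1]+\Lambda_{\gamma_n}[x_2]$ of the measures $M_n$ are bounded, and we may take a weak limit point.

*3 implies 4.* By Lemmas 2.1 and 2.3, $\Lambda_\sigma$ is a limit of forms of conductivities. By (D), each of these is a limit of forms of scalar conductivities. A scalar conductivity can be mollified, and the forms converge again.

A diagonal argument gives smooth scalars $\gamma_n$ with $\Lambda_{\gamma_n}[h]\to\Lambda_\sigma[h]$ on a countable $C^1$-dense set containing $x_1$ and $x_2$. By (1), the seminorms $\Lambda_{\gamma_n}[h]^{1/2}$ are then uniformly bounded by $C\|h\|_{C^1}$. So is $\Lambda_\sigma[h]^{1/2}$. Hence the convergence holds for all $h$. $\Box$

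The last argument applies to every conductivity $A$. In particular $\Lambda_A$ is totally positive.

We also record that
$$\Lambda_\sigma\le C\Lambda_1\quad\Longrightarrow\quad\nu=0.\tag{13}$$
Indeed $\Lambda_\sigma[h]\ge\int h'^2\,d\nu$. The voltages $\cos N\theta$ and $\sin N\theta$ therefore give $N^2\nu(T)\le2\pi CN$ for every $N$.

**Proof of Theorem 1.4.** Existence follows from Theorem 1.3. Let $\sigma$ be any generalized conductivity with $\Lambda_\sigma=\Lambda_A$, and take regular $\sigma_n\to\sigma$. Then $\Lambda_{\sigma_n}\to\Lambda_A$. By (13), $\sigma$ has no mass on $T$, so
$$\lim_{r\uparrow1}\limsup_{n\to\infty}\int_{r\le|x|\le1}\operatorname{tr}\sigma_n=0.\tag{14}$$

*Step 1: the conjugates.* For smooth $h$, let $u_n^h$ and $v_n^h$ be the solution and its normalized conjugate for $\sigma_n$. Lemma 2.2 gives
$$|\nabla v_n^h|\le L\operatorname{tr}\sigma_n .$$
So $v_n^h$ is bounded in $W^{1,1}(D)$ and precompact in $L^1(D)$. For $1/2<r<1$ we have the trace inequality
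$$\|v\|_{L^1(T)}\le C_r\|v\|_{L^1(D)}+2\int_{r<|x|<1}|\nabla v| .$$
Applied to differences and combined with (14), it shows that the traces are precompact in $L^1(T)$. Since $\int_Tg\,dv_n^h=\Lambda_{\sigma_n}[h,g]\to\Lambda_A[h,g]$ for smooth $g$, we conclude that
$$v_n^h\to v^h\quad\text{in }L^1(T).\tag{15}$$

Normalize the potentials by $\nabla\varphi_n=(-v_n^{x_2},v_n^{x_1})$ and $\varphi_n(0)=0$. These convex functions have gradients bounded in $L^1$. Along a subsequence they converge locally uniformly to a potential $\varphi$ of $\sigma$.

Fix a point $x\in D$ at which $\varphi$ is differentiable. The maximum principle for $v_n^h$, used on the circles of radii between $\rho$ and $2\rho$, gives
$$\operatorname*{osc}_{B(x,\rho)}v_n^h\le\frac L\rho\int_{B(x,2\rho)}\Delta\varphi_n\le4\pi L\sup_{B(x,2\rho)}|\nabla\varphi_n-\nabla\varphi(x)| .$$
By convexity, $\nabla\varphi_n(x_n)\to\nabla\varphi(x)$ whenever $x_n\to x$. Therefore
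$$\lim_{\rho\to0}\limsup_{n\to\infty}\operatorname*{osc}_{B(x,\rho)}v_n^h=0.\tag{16}$$
Together with the $L^1$ bound, this shows that $v_n^h(x)$ is bounded.

For $F=u^h+iv^h+ic\in\mathcal X$, with $h$ smooth and $c$ real, put $F_n=u_n^h+iv_n^h+ic$. Let $\ell(F)$ be the limit of $F_n(x)$ along a fixed free ultrafilter. Then $\ell$ is real-linear.

*Step 2: $\ell(F)\in F(\overline D)$.* Fix $F$. Pass to a subsequence along which $F_n(x)\to\ell(F)$ and $u_n^h$ converges uniformly to a function $u$. We may assume that $u$ is not constant in any neighbourhood of $x$. Otherwise we replace $h$ by $h+\varepsilon x_1$, which replaces $u$ by $u+\varepsilon x_1$, and let $\varepsilon\to0$ at the end. By (15) we may also assume that $F_n\to F$ almost everywhere on $T$.

Write $\ell(F)=t_0+is_0$, and suppose that $F(\overline D)$ misses the closed square with this centre and side $2d$. The curve $F|_T$ then has winding number zero about every point of the square.

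Almost every $t\in(t_0-d,t_0+d)$ has two properties: it is a regular value of $h$, and $F_n\to F$ at each of the finitely many points of $h^{-1}(t)$. The second holds because $h$ maps null sets to null sets. For such $t$, the winding number of $F_n|_T$ about $t+is$ equals
$$-\sum\operatorname{sign}h'(p),$$
where the sum is over the $p\in h^{-1}(t)$ with $\operatorname{Im}F_n(p)>s$. The same formula holds for $F$. So for large $n$ the curve $F_n|_T$ avoids the segment $\{t+is:|s-s_0|\le d\}$ and has winding number zero about it. Since $F_n$ is quasiregular, the argument principle shows that it omits this segment in $D$.

By (16) there is a small disc $B$ about $x$ on which $|\operatorname{Im}F_n-s_0|<d$ for large $n$. The set $u(B)$ is a nondegenerate interval containing $t_0$. Choose $t$ as above in its interior. For large $n$ the function $u_n^h$ takes the value $t$ in $B$, so $F_n$ meets the omitted segment. This contradiction completes Step 2.

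*Step 3: conclusion.* By density, $\ell$ extends to $\mathcal X$ and still satisfies $\ell(F)\in F(\overline D)$. By Proposition 3.1 it is evaluation at a point $y$. Taking $h=x_1$ and $h=x_2$ gives
$$x=U_A(y),\qquad\nabla\varphi(x)=W_A(y).$$
Thus $\nabla\varphi=W_A\circ U_A^{-1}$ almost everywhere. The right side is continuous, so $\varphi\in C^1(D)$, and $\sigma$ is uniquely determined.

By (4), $\det\nabla W_A=\det A\,\det\nabla U_A$. Both maps are in $W^{1,p}$ with $p>2$, so the area formula applies to them. Almost every vector is the gradient of the convex function $\varphi$ at no more than one point. Hence, for Borel sets $E\subset D$,
$$|\nabla\varphi(E)|=\int_{U_A^{-1}(E)}\det\nabla W_A\,dy=\int_E\det A\circ U_A^{-1}\,dx.\tag{17}$$

Finally let $\Lambda_{\Gamma_n}\to\Lambda_A$. By (7), Lemma 2.3 and uniqueness, the whole sequence $\sigma_{\Gamma_n}$ converges weakly to $\sigma$. After an affine normalization the potentials converge as distributions, and so locally uniformly by convexity. Monge–Ampère measures are continuous under this convergence [Fi, Chapter 2]. Now (5) follows from (17). $\Box$

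**Proof of Theorem 1.5.** Let $\Lambda=\Lambda_A$. Condition 1 was shown above, and condition 2 holds because $A$ is bounded. Condition 3 holds for every sequence by (5).

Conversely, assume conditions 1–3, and let $\sigma$ be a weak limit point of $\sigma_{\Gamma_n}$. Then $\Lambda_\sigma=\Lambda$, and $\sigma$ has no mass on $T$ by (13). The Monge–Ampère measure of its potential $\varphi$ has a density between $\gamma_-^2$ and $\gamma_+^2$.

We first find regular $\sigma_n\to\sigma$ with $\gamma_-^2\le\det\sigma_n\le\gamma_+^2$. For $r<1$, the function $\varphi^r=r^{-2}\varphi(r\,\cdot)$ has the same Monge–Ampère bounds on the disc of radius $1/r$. Choose a concentric disc of radius between $1$ and $1/r$. Solve the Dirichlet problem for the Monge–Ampère equation there, using mollifications of the density and of the boundary values of $\varphi^r$. The solutions are smooth [CNS]. They converge uniformly to $\varphi^r$, by the comparison principle and Alexandrov's estimate [Fi, Chapter 2]. Letting $r\uparrow1$ as in Lemma 2.1 gives the required sequence. It satisfies (14), and $\Lambda_{\sigma_n}\to\Lambda$.

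By isothermal coordinates and the Riemann mapping theorem, $\sigma_n=(G_n)_*\gamma_n$. Here $\gamma_-\le\gamma_n\le\gamma_+$ is scalar, and $G_n$ is an orientation-preserving diffeomorphism of $\overline D$ that fixes three given points of $T$. The energies
$$\int_D\gamma_n|\nabla G_n|^2=\int_D\operatorname{tr}\sigma_n$$
are bounded. By the Courant–Lebesgue lemma the $G_n$ are equicontinuous on $\overline D$. Along a subsequence, $G_n|_T$ converges uniformly to a monotone map $f:T\to T$ of degree one, and $\gamma_n$ G-converges to a conductivity $B$.

Fix a smooth $h$, and let $u_n^h$ be the solution for $\sigma_n$. The function $w_n=u_n^h\circ G_n$ is a $\gamma_n$-solution with energy $\Lambda_{\sigma_n}[h]$. By (D), it converges weakly to the $B$-solution with trace $h\circ f$, and the energy densities converge in $D$. By Lemma 2.2,
$$\int_{|y|>r}\gamma_n|\nabla w_n|^2\le L^2\int_{G_n(\{|y|>r\})}\operatorname{tr}\sigma_n .$$
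By equicontinuity and (14), the upper limit of the right side as $n\to\infty$ tends to zero as $r\uparrow1$. So no energy is lost at the boundary, and
$$\Lambda[h]=\Lambda_B[h\circ f].\tag{18}$$

Condition 2 now gives $\Lambda_1[h\circ f]\le C'\Lambda_1[h]$. Suppose that $f$ had a constant value $p$ on an arc. Points have zero $H^{1/2}$ capacity, so there are smooth $h_j$ with $h_j(p)=1$, supports shrinking to $p$, and $\Lambda_1[h_j]\to0$. But $h_j\circ f$ equals $1$ on one fixed arc and, for large $j$, equals $0$ on another. Hence $\Lambda_1[h_j\circ f]$ is bounded below, a contradiction.

Thus $f$ is a homeomorphism, and composition with it is bounded on $H^{1/2}(T)/\mathbb R$. By a theorem of Nag and Sullivan [NS], such a homeomorphism is quasisymmetric. It therefore extends to a quasiconformal self-map $G$ of $D$. Then $A=G_*B$ is a conductivity, and $\Lambda=\Lambda_A$ by (18).

By Theorem 1.4 and (17), $\gamma_-^2\le\det A\circ U_A^{-1}\le\gamma_+^2$ almost everywhere. Since $\det\nabla U_A>0$ almost everywhere, $\det A$ satisfies the same bounds. $\Box$

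## 5. Electrode model.

Let $\gamma$ be a scalar conductivity in a domain $\Omega$ for which there is a bi-Lipschitz map $F_m:\overline\Omega\to\overline D$. Put $f_m=F_m|_{\partial\Omega}$. Attach electrodes $e_1,\dots,e_n$ in cyclic order, with contact impedances $z_j>0$. In the complete electrode model [SCI], the power needed to hold them at voltages $V\in\mathbb R^n$ is
$$E_n[V]=\min_{u\in H^1(\Omega)}\Big\{\int_\Omega\gamma|\nabla u|^2\,dx+\sum_j\frac1{z_j}\int_{e_j}|u-V_j|^2\,ds\Big\}.$$
The measured quantity is the matrix of this quadratic form.

We let $n\to\infty$ and assume that $\max_jz_j\to0$. We also assume, for a fixed $c\in(0,1)$, that $f_m(e_j)$ is an arc of length at least $c/n$ contained in
$$I_j=\{e^{i\theta}:|\theta-2\pi j/n|\le(1-c)\pi/n\}.$$
The map $f_m$ serves only to state that the electrodes are spread out. The reconstruction does not use $\Omega$, $f_m$, the $z_j$, or the positions and sizes of the electrodes.

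**Proposition 5.1.** *Each $E_n$ is the response of a network $\Gamma_n$ with boundary nodes $p_j=e^{2\pi ij/n}$. For every choice of such networks,*
$$\int\chi\,d\mu_{\Gamma_n}\to\int_D\chi\,(\gamma\circ U^{-1})^2\,dx,\qquad\chi\in C_c(D),$$
*where $U:\Omega\to D$ is the homeomorphism solving $\nabla\cdot\gamma\nabla U=0$ with $U|_{\partial\Omega}=f_m$.*

**Proof.** Put $A=(F_m)_*\gamma$. In the disc, $E_n[V]$ is the minimum of
$$\int_DA\nabla u\cdot\nabla u\,dx+\sum_j\int_{I_j}\beta\,|u-V_j|^2\,d\theta .$$
For each $n$ the weight $\beta$ is bounded and vanishes off the arcs $f_m(e_j)$. Its essential infimum on these arcs tends to infinity with $n$.

Extend $A$ to a conductivity $A_\varepsilon$ in $|x|<2$, by giving the annulus $1<r<2$ the energy
$$\iint\big(\beta(\theta)|\partial_ru|^2+\varepsilon|\nabla u|^2\big)\,dr\,d\theta .$$
Choose smooth functions $h_j\ge0$ of $\theta$, equal to one on $I_j$ and supported in disjoint arcs. As $\varepsilon\downarrow0$, the number $\Lambda_{A_\varepsilon}[\sum V_jh_j]$ decreases to the infimum of the energy with $\varepsilon=0$. This infimum is $E_n[V]$. One inequality follows from Cauchy–Schwarz on each ray. The other follows by taking $u$ smooth in $\overline D$ and affine in $r$ outside.

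The entries of $E_n$ are therefore the limits of $\Lambda_{A_\varepsilon}[h_i,h_j]$. The forms $\Lambda_{A_\varepsilon}$ are totally positive, and $E_n$ vanishes on constant vectors. So (B) provides a network.

By Theorem 1.4 it remains to show that $E_n[(h(p_j))_j]\to\Lambda_A[h]$ for smooth $h$. Let $h^{(n)}$ equal $h(p_j)$ on $I_j$ and be affine in $\theta$ on the gaps. These functions are uniformly Lipschitz and converge uniformly to $h$, hence also in $H^{1/2}$. Thus
$$\limsup E_n[(h(p_j))_j]\le\lim\Lambda_A[h^{(n)}]=\Lambda_A[h].$$

The minimizers $u_n$ satisfy $|u_n|\le\max|h|$, so they are bounded in $H^1(D)$. Let $u$ be a weak limit point. The traces converge in $L^2(T)$ along the corresponding subsequence, and the integral of $|u_n-h|^2$ over $\bigcup_jf_m(e_j)$ tends to zero. Every weak-$*$ limit of the indicator functions of these sets is at least $c/2\pi$. Hence $u|_T=h$, and lower semicontinuity gives the matching lower bound. $\Box$

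## 6. Examples.

*Condition 3 of Theorem 1.5 cannot be omitted.* Let $\varphi=\max(|x|^2/2,1/8)$ and $\nu=0$. This describes an annulus of conductivity one, with a conducting wire along its inner circle $r=1/2$. For the $n$th Fourier mode, the condition on that circle is $r\partial_ru=n^2u$. Hence, for $n\neq0$,
$$\Lambda_\sigma e^{in\theta}=|n|\,\frac{1+\rho_n}{1-\rho_n}\,e^{in\theta},\qquad\rho_n=4^{-|n|}\,\frac{|n|-1}{|n|+1}.$$
This form is totally positive, and it differs from $\Lambda_1$ by an operator with a real-analytic kernel. But $\varphi\notin C^1$, so by Theorem 1.4 it is not the form of any conductivity.

*Generalized conductivities are not always unique.* Put boundary nodes at the cube roots of unity. A star with conductances $3$ and a triangle with conductances $1$ have the same response. Lemma 2.3, applied to constant sequences, shows that their measures $\sigma_\Gamma$ have the same Dirichlet-to-Neumann form. Yet $\mu_\Gamma$ is an atom of mass $9\sqrt3/4$ for the star and is zero for the triangle. Theorem 1.4 says that this ambiguity disappears in the limit when the data come from a conductivity.

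## 7. Discussion.

By Theorem 1.3, every constraint on planar EIT data that is preserved under limits is a consequence of total positivity. In particular, no such constraint can detect an incorrectly modeled boundary, because $\Lambda_m$ is always a limit of data of scalar conductivities in the model domain. The theorem is specific to the plane. In three dimensions, limits of diffusion energies include arbitrary nonlocal interactions [CS]; compare [BC] for the planar case.

Theorem 1.4 also covers noisy data, since the networks need only fit the measurements in the limit. Planarity then supplies the compactness that is usually obtained from a penalty term.

The results have some limitations. The convergence of the images is weak, we obtain no rate, and we have not tested the method numerically. Proposition 5.1 requires the contact impedances to tend to zero. Condition 3 of Theorem 1.5 is asymptotic, and we do not know whether it can be replaced by closed-form inequalities between minors. Finally, the deformation $U$ depends on $\gamma$, unlike the Teichmüller deformation of [KLO], so the step in Remark 1 is needed before images of different conductivities are compared.
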